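\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\ti}{\tilde}
\newcommand{\downto}{\downarrow}
\newcommand{\weakto}{\rightharpoonup}
\newcommand{\Rm}{{\mathrm{Rm}}}
\newcommand{\Ric}{{\mathrm{Ric}}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\cone}{{\mathcal C}}
\newcommand{\avg}{\frac1{2\pi}\int_0^{2\pi}}
\DeclareMathOperator{\diam}{diam}

\title{\sc ricci flow is not determined \\ by its time zero limit \\ in higher dimensions}
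\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\parskip 8pt
\parindent 0pt

\maketitle

\begin{abstract}
By work of Peachey and Topping \cite{PT}, and of Topping and Yin \cite{TY3,TY4}, a complete Ricci flow on a surface for $t\in(0,T)$ always has a weak limit as $t\downto0$, and this limit determines the flow. We show that both statements fail on every closed manifold of dimension at least three, even for flows whose curvature is $o(1/t)$. Every smooth metric is the time zero limit of infinitely many different smooth Ricci flows that are uniformly bi-Lipschitz to it and whose distances and volume measures both converge. This follows from an $h$-principle: after scaling, any Ricci flow can be approximated by flows coming out of any given metric in this sense. We also start the flow from an arbitrary bounded measurable metric, attained in $L^p$, and show that a bi-Lipschitz bound on smooth initial data gives no bound on the volume an instant later.
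\end{abstract}

\section{Introduction}

Many Ricci flows are smooth only for positive times. Expanding solitons are of this type, as are the flows that are used to smooth singular spaces. One would like to attach initial data to such a flow by letting $t\downto 0$, and then to recover the flow from that data.

In two dimensions this programme has been carried out in full. Topping and Yin \cite{TY3,TY4} proved existence and uniqueness of a complete conformal Ricci flow whose volume measure $\mu_{g(t)}$ converges weakly to a given nontrivial nonatomic Radon measure on a Riemann surface. Peachey and Topping \cite{PT} proved that the volume measure of \emph{every} complete Ricci flow on a surface has a nonatomic weak limit, which can vanish only for expanding hyperbolic metrics. They used the resulting bijection to classify two-dimensional expanding solitons, and asked what replaces it in higher dimensions.

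The known results in higher dimensions point towards rigidity. Simon \cite{Simon} and Koch and Lamm \cite{KL} solved the flow from small $L^\infty$ perturbations of smooth metrics, and Burkhardt-Guim \cite{BG} showed that a flow on a closed manifold that attains a continuous metric in $C^0$ is unique up to isometry. Suppose instead that only the distance $d_{g(t)}$ is known to converge, and that $|\Rm|\leq C/t$. Deruelle, Schulze and Simon \cite{DSS} showed that if the limit is smooth and the Ricci curvature is bounded below, then the flow is the classical one. Flower, Lee and Schulze \cite{FLS} recently proved uniqueness from singular limits when the sectional curvature is nonnegative. Without a lower curvature bound the distance is not enough: Topping and Yin \cite{TY3} found a nonflat flow on the plane whose distance converges to the Euclidean one. That flow is betrayed by its volume measure, which in the limit carries extra mass on a line. The natural candidate for initial data in higher dimensions is therefore the distance \emph{together with} the volume measure.

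Our first theorem rules this out, for every smooth initial metric. Throughout the paper, $M$ is a closed connected smooth manifold of dimension $n\geq3$.

\begin{thm}[Nonuniqueness from every smooth metric]
\label{nonuniq_thm}
Let $g_0$ be any smooth metric on $M$. There exist $T>0$ and infinitely many pairwise nonisometric smooth Ricci flows $\ti g(t)$ on $M$, for $t\in(0,T]$, each with the following properties.
\begin{enumerate}
\item[(i)] There is a homeomorphism $\Phi_0:M\to M$ such that, as $t\downto0$,
$$d_{\ti g(t)}(x,y)\to d_{g_0}(\Phi_0(x),\Phi_0(y))\ \text{ uniformly,}\qquad (\Phi_0)_*\mu_{\ti g(t)}\weakto\mu_{g_0}.$$
\item[(ii)] $t\max_M|\Rm(\ti g(t))|\to0$ as $t\downto0$.
\item[(iii)] For all small $t$, $(M,\ti g(t))$ is bi-Lipschitz diffeomorphic to $(M,g_0)$ with a constant depending only on $n$.
\end{enumerate}
\end{thm}

The extra flows can be made to do almost anything. To say this precisely we fix a smooth background metric $\bar g$, with connection $\bar\nabla$, and consider the Ricci-DeTurck flow
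\begin{equation}
\label{RDT}
\frac{\partial g}{\partial t}=-2\Ric(g)+\mathcal L_Wg,\qquad W^k=g^{ij}\big(\Gamma^k_{ij}-\bar\Gamma^k_{ij}\big).
\end{equation}
By a \emph{solution} we always mean a smooth solution of \eqref{RDT}. If $g(t)$ is a solution for $t\in(0,T]$, and $\Phi_t$ is the flow of $-W$ with $\Phi_T$ the identity, then $\ti g(t)=\Phi_t^*g(t)$ is the \emph{associated Ricci flow}. All $L^p$ norms are taken with respect to $\bar g$.

\begin{defn}
\label{tame_def}
A solution $g(t)$, $t\in(0,T]$, is \emph{tame} if $t^{1/10}\bar g\leq g(t)\leq t^{-1/10}\bar g$ for all small $t$, and for every $m\geq1$,
$$t^{m/2}\max_M|\bar\nabla^mg(t)|_{g(t)}\to0\quad\text{ as }t\downto0.$$
\end{defn}

A tame solution has curvature $o(1/t)$, and its diffeomorphisms $\Phi_t$ converge to a homeomorphism (Lemma \ref{tame_lem}).

Given metrics $G$ and $g_0$, let $e^{2a_1}\leq\dots\leq e^{2a_n}$ be the eigenvalues of $G$ with respect to $g_0$, and define $\ba(G,g_0):=(a_1,\dots,a_n):M\to\R^n$. Write $\one=(1,\dots,1)$. Because $1/\sqrt n<\frac23$, we can fix $\beta=\beta(n)>1/\sqrt n$ so that every unit vector in the closure of the cone
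$$\cone:=\{a\in\R^n\ :\ |a|<\beta\,\one\cdot a\}$$
has all its entries in $(0,\frac23)$. We say that $G$ \emph{dominates} $g_0$ if $\ba(G,g_0)$ takes values in $\cone$. For example, $e^{2f}g_0$ dominates $g_0$ whenever $f>0$. If $g_0$ is continuous, then \emph{every} smooth metric dominates $g_0$ once it has been multiplied by a large constant.

\begin{thm}[An $h$-principle for Ricci flow]
\label{hprinciple_thm}
Let $g_0$ be a continuous metric on $M$ and let $g_1$ be a smooth metric that dominates $g_0$. Then there exists $\Lambda<\infty$ with the following property. Let $\hat g(t)$, $t\in[0,T]$, be a solution with $\hat g(0)=\alpha g_1$ for any constant $\alpha\geq1$. Then $\hat g$ is a limit in $C^\infty_{loc}(M\times(0,T])$ of tame solutions $g(t)$, each of which satisfies, as $t\downto0$,
\begin{enumerate}
\item[(i)] $(1-o(1))g_0\leq g(t)\leq\Lambda g_0$;
\item[(ii)] $g(t)\to g_0$ in $L^p$ for every $p<\infty$;
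\item[(iii)] $d_{g(t)}\to d_{g_0}$ uniformly.
\end{enumerate}
If $g_1=\alpha_1g_0$ for a constant $\alpha_1\in(1,2]$, then $\Lambda$ depends only on $n$.
\end{thm}

For instance, a flow coming out of a flat torus can double in size in an arbitrarily short time. Since $S^n$ carries metrics of negative Ricci curvature \cite{Lohkamp}, a flow coming out of the round sphere can acquire negative Ricci curvature everywhere.

The theorem also says something about classical flows. Take $g_1=2g_0$ with $\alpha$ large and $T$ small, and restart $g(t)$ at a very small positive time. As $\Lambda$ does not depend on $\alpha$, we obtain:

\begin{cor}[Instantaneous inflation]
\label{inflation_cor}
There exists $\Lambda=\Lambda(n)$ such that for every smooth metric $g_0$ on $M$ and every $\ep>0$, there is a smooth metric $g$ with $\frac12g_0\leq g\leq\Lambda g_0$ whose classical Ricci flow has volume greater than $1/\ep$ at some time less than $\ep$.
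\end{cor}

The smallness hypothesis in \cite{Simon,KL} is thus needed both for uniqueness and for a priori bounds. If we give up the bi-Lipschitz bound and the convergence of distances, then $\hat g$ need bear no relation to $g_0$, and $g_0$ can be rough. We call $g_0$ a \emph{bounded measurable metric} if it is measurable and $C^{-1}\bar g\leq g_0\leq C\bar g$ for some $C$.

\begin{thm}[Flows from measurable metrics]
\label{meas_thm}
Let $g_0$ be any bounded measurable metric on $M$ and let $1\leq p<\infty$. Then there exist tame solutions with $g(t)\to g_0$ in $L^p$ as $t\downto0$. In fact, every solution $\hat g(t)$, $t\in[0,T]$, is a limit of such solutions in $C^\infty_{loc}(M\times(0,T])$.
\end{thm}

Finally, neither half of the theorem of Peachey and Topping on time zero limits survives.

\begin{thm}[Flows with trivial limit or no limit]
\label{nolimit_thm}
There exist smooth Ricci flows $\ti g_1(t)$ and $\ti g_2(t)$ on $M$, for $t\in(0,T]$, with curvature $o(1/t)$ and diameter tending to zero as $t\downto0$, such that
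\begin{enumerate}
\item[(i)] the volume of $\ti g_1(t)$ tends to zero as $t\downto0$;
\item[(ii)] every Radon measure on $M$ is the weak limit of $\mu_{\ti g_2(t_i)}$ for some sequence $t_i\downto0$.
\end{enumerate}
\end{thm}

\begin{rmk}
The last four results are false on the torus $T^2$, where the flow preserves area. The curvature bound in Theorem \ref{nonuniq_thm} cannot be replaced by one that is integrable in time, because $\ti g(t)$ would then converge in $C^0$ and \cite{BG} would apply. We do not know whether every bounded measurable metric can be attained by a solution that stays uniformly equivalent to $\bar g$.
\end{rmk}

Our flows are built backwards in time. A small rapid oscillation of a metric dies out almost at once under the flow, but it leaves behind a change that is quadratic in its amplitude. A given metric can therefore be reached, as accurately and as quickly as we like, from a metric that oscillates about a slightly different one. That metric can be reached in turn from one with much finer oscillations, and so on. At a typical point of $M$, the vector $\ba$ then performs a random walk with drift, which we can steer by choosing the oscillations. The main observation is that when $n\geq3$, the drift can confine this walk to a large bounded subset of $\cone$ and drive it to the vertex.

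The iteration of ever finer oscillations is the idea of convex integration, going back to Nash \cite{Nash}, and our bookkeeping resembles the laminates of M\"uller and \v Sver\'ak \cite{MS}. For the Navier-Stokes equations, the quadratic transfer from high to low frequencies was used by Bourgain and Pavlovi\'c \cite{BP} to prove norm inflation. It was iterated by Coiculescu and Palasek \cite{CP}, and by Cheskidov, Dai and Palasek \cite{CDP}, to produce nonuniqueness among solutions that are smooth after the initial time. Our building blocks are Ricci flows with torus symmetry, as studied by Hamilton \cite[\S11]{formations} and by Lott and Sesum \cite{LS}.

\section{Estimates for the Ricci-DeTurck flow}

This section collects the analytic facts that we need. The methods are those of Shi \cite{Shi} and Simon \cite{Simon}. We give the arguments because our metrics are not close to the background metric.

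For continuous metrics $g$ and $G$, let $D(g,G)$ be the least $D\geq0$ with $e^{-D}G\leq g\leq e^DG$ on $M$. This is a distance, and it is comparable to $\max_M|g-G|_G$ when either is small. If $G$ is smooth, with connection $\nabla$, then \eqref{RDT} can be written
\begin{equation}
\label{RDT2}
\square g=g^{-1}*g^{-1}*\nabla g*\nabla g+B_1(x,g)*\nabla g+B_0(x,g),\qquad \square:=\partial_t-g^{ab}\nabla_a\nabla_b;
\end{equation}
see \cite[Lemma 2.1]{Shi}. The quadratic term is universal, while $B_0$ and $B_1$ are smooth and depend on $G$ and $\bar g$. If $G=\bar g$, then $B_1=0$ and $B_0=g^{-1}*g*\Rm(\bar g)$. Equation \eqref{RDT} is invariant under parabolic rescaling, and is unchanged if $\bar g$ is multiplied by a constant.

\begin{lem}
\label{reg_lem}
There exist $\ep_0>0$ and constants $C_m$, depending only on $n$ and $m$, such that for each smooth metric $G$ and each $m\geq1$ there is $\rho>0$ with the following property. If a solution satisfies $D(g(s),G)\leq\ep\leq\ep_0$ for $s\in[t-r^2,t]$, where $r\leq\rho$, then
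$$|\nabla^mg(t)|_G\leq C_m\sqrt\ep\,r^{-m}.$$
\end{lem}

\begin{proof}
Rescale so that $r=1$. If $\rho$ is small, then $G$ now has injectivity radius at least one, and $\Rm(G)$, $B_0$ and $B_1$ are bounded by one together with any fixed number of derivatives. For $h=g-G$ and $\ep_0$ small, \eqref{RDT2} gives
$$\square|h|^2\leq-|\nabla h|^2+C,\qquad \square|\nabla h|^2\leq-|\nabla^2h|^2+C(1+|\nabla h|^4),$$
with $C=C(n)$. Let $F=(\kappa+|h|^2)|\nabla h|^2$. The cross term in $\square F$ is at most $C|h||\nabla h|^2|\nabla^2h|$. Choosing first $\kappa$ and then $\ep_0$ small, depending on $n$, we obtain
$$\square F\leq-\tfrac12|\nabla h|^4+C\leq-F^2+C.$$
The maximum principle bounds $|\nabla h|$ on $[t-\frac12,t]$, and interior parabolic estimates then bound $h(t)$ in $C^{2m}$. Interpolating with $|h|\leq C\ep$ gives the result.
\end{proof}

In particular, a solution can be continued for as long as it stays within $\ep_0$ of a fixed smooth metric. Also, a sequence of solutions that converges locally uniformly to a continuous family of metrics must converge smoothly.

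\begin{lem}
\label{stab_lem}
Let $\check g(t)$, $t\in[0,T]$, be a smooth family of metrics that satisfies \eqref{RDT} up to an error term $\mathcal E$. Taking norms with respect to $\bar g$, suppose that
$$A^{-1}\bar g\leq\check g\leq A\bar g,\qquad|\bar\nabla\check g|+|\bar\nabla^2\check g|+|\Rm(\bar g)|\leq A.$$
Then there exists $C=C(n,A,T)$ such that if $g(0)$ is a smooth metric and
$$\de:=\max|g(0)-\check g(0)|+\max|\mathcal E|\leq1/C,$$
then the solution starting at $g(0)$ exists on $[0,T]$ and satisfies $|g-\check g|\leq C\de$.
\end{lem}

\begin{proof}
Use \eqref{RDT2} with $G=\bar g$, and set $h=g-\check g$. While $|h|$ is less than a small constant depending on $n$ and $A$, we have $|\square h|\leq C(|h|+|\bar\nabla h|+|\bar\nabla h|^2+\de)$, and hence $\square|h|^2\leq C|h|^2+C\de^2$. The maximum principle gives the estimate for as long as the solution exists. It cannot cease to exist at a time $t_*\leq T$, by Lemma \ref{reg_lem} with $G=\check g(t_*)$.
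\end{proof}

Our flows will be assembled from pieces of the following kind.

\begin{defn}
Let $G$ and $G'$ be smooth metrics. An \emph{$(\ep,\de)$-step from $G'$ to $G$} is a solution $\gamma(t)$, $t\in[0,\tau]$, with $0<\tau\leq\de$ and
$$\gamma(0)=G',\qquad D(\gamma(t),G)\leq\ep\ \text{ for all }t,\qquad D(\gamma(\tau),G)\leq\de.$$
\end{defn}

\begin{lem}
\label{L2_lem}
There exists $C=C(n)$ such that for each smooth metric $G$, each $\ep\in(0,1/C]$ and each $\de>0$, there is $\zeta>0$ with the following property. If $G'$ is smooth, $D(G',G)\leq\ep$ and $\|G'-G\|_{L^2}\leq\zeta$, then there is a $(C\ep,\de)$-step from $G'$ to $G$.
\end{lem}

\begin{proof}
Let $g(t)$ and $G(t)$ be the solutions starting at $G'$ and $G$. Set $h=g(t)-G(t)$, and use the norm and connection of $G$. For a short time depending on $G$, and while $|h|$ is less than a small constant depending only on $n$, \eqref{RDT2} gives $|\square h|\leq C(n)|\nabla h|^2+C_G(|h|+|\nabla h|)$. Hence
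$$\square|h|^2\leq-|\nabla h|^2+C_G|h|^2.$$
Integration by parts gives
$$\int_M g^{ab}\nabla_a\nabla_b|h|^2\,d\mu_G\leq\int_M\big(C(n)|\nabla h|+C_G\big)|h||\nabla h|\,d\mu_G,$$
which can be absorbed by the two terms on the right of the previous inequality. So there exists $\tau=\tau(G,\ep,\de)\leq\de$ such that on $[0,\tau]$ the solution $g(t)$ exists, the $L^\infty$ and $L^2$ norms of $h$ with respect to $G$ at most double, and $D(G(t),G)\leq\min\{\ep,\de/2\}$. By Lemma \ref{reg_lem}, $|\nabla h(\tau)|$ is bounded independently of $G'$. Therefore $\max|h(\tau)|$ is as small as we like if $\zeta$ is small.
\end{proof}

\begin{lem}
\label{tame_lem}
If $g(t)$ is tame, then $t\max_M|\Rm(g(t))|\to0$, and $\Phi_t$ converges uniformly to a homeomorphism $\Phi_0$, as $t\downto0$. If $\mu_{g(t_i)}\weakto\mu$ for a sequence $t_i\downto0$, then $(\Phi_0)_*\mu_{\ti g(t_i)}\weakto\mu$.
\end{lem}

\begin{proof}
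For small $t$ we have $|\Rm(g)|_g\leq C(|\bar\nabla^2g|_g+|\bar\nabla g|_g^2+t^{-1/5})$, which gives the first assertion. Also $|W|_g\leq C|\bar\nabla g|_g\leq t^{-1/2}$, so $|W|_{\bar g}\leq t^{-11/20}$. Thus $\Phi_t$ converges uniformly to a continuous surjection $\Phi_0$, with $d_{\bar g}(\Phi_t,\Phi_0)\leq Ct^{9/20}$. If $\Phi_0(x)=\Phi_0(y)$, then
$$d_{\ti g(t)}(x,y)=d_{g(t)}(\Phi_t(x),\Phi_t(y))\leq Ct^{2/5}.$$
On the other hand, $|\Ric|\leq\frac1{4t}$ on some interval $(0,t_0]$, where consequently $d_{\ti g(t)}\geq(t/t_0)^{1/4}d_{\ti g(t_0)}$. This forces $x=y$. The last assertion holds because $(\Phi_t)_*\mu_{\ti g(t)}=\mu_{g(t)}$, and $f\circ\Phi_t\to f\circ\Phi_0$ uniformly for each continuous $f$.
\end{proof}

\section{Plane waves}

In this section we compute what is left behind by a single oscillation. Let $e_1,\dots,e_n$ be the standard basis of $\R^n$ and fix an index $j$. On $\R^n$, with the Euclidean background, consider metrics
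$$g=\sum_{i=1}^ne^{2u_i}\,dz^i\otimes dz^i,$$
where $u=(u_1,\dots,u_n)$ depends only on $t$ and $y=z^j\in\R/2\pi\Z$. A prime denotes $\partial/\partial y$, and we write $\Sigma=\sum_{i\neq j}u_i$. The Ricci tensor is diagonal, with eigenvalues
$$-e^{-2u_j}\big(u_i''+(\Sigma'-u_j')u_i'\big)\quad(i\neq j),\qquad -e^{-2u_j}\Big(\Sigma''-u_j'\Sigma'+\sum_{i\neq j}(u_i')^2\Big),$$
and $W=e^{-2u_j}(u_j'-\Sigma')\frac{\partial}{\partial y}$. Hence \eqref{RDT} becomes
\begin{equation}
\label{wave_eq}
\frac{\partial u}{\partial t}=e^{-2u_j}\Big[u''+\big(|u'|^2-2(u_j')^2\big)e_j\Big].
\end{equation}
Define the quadratic map $b_j:\R^n\to\R^n$ by
\begin{equation}
\label{drift_def}
b_j(\xi):=-\xi_j\,\xi+\big(\xi_j^2-\tfrac12|\xi|^2\big)e_j=-\xi_j(\xi-\xi_je_j)-\tfrac12|\xi|^2e_j,
\end{equation}
and note that $|b_j(\xi)|\leq|\xi|^2$. Integrating \eqref{wave_eq} by parts, we find that the mean $\bar u$ of $u$ over the circle evolves by
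\begin{equation}
\label{mean_eq}
\frac{d\bar u}{dt}=-\frac1\pi\int_0^{2\pi}e^{-2u_j}\,b_j(u')\,dy.
\end{equation}

\begin{lem}
\label{wave_lem}
There exists $C=C(n)$ such that the following holds. Let $\xi\in\R^n$ be a unit vector, let $0<\ep\leq1/C$, and let $S\geq\log(1/\ep)$. Then there are solutions $u^\si(y,t)$ of \eqref{wave_eq} for $t\geq0$, depending smoothly on $\si\in[0,\ep]$, such that
\begin{enumerate}
\item[(a)] $\|u^\si(\cdot,t)\|_{C^2}\leq C\si$ for all $t\geq0$;
\item[(b)] $|u^\si(\cdot,t)|\leq Ce^{-S/4}$ for all $t\geq S$;
\item[(c)] $u^\si(y,0)=\si\xi\cos y+\frac{\si^2}2b_j(\xi)+w^\si$, where $w^\si\in\R^n$ and $|w^\si|\leq C\ep\si^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $v$ solve \eqref{wave_eq} with $v(y,0)=\si\xi\cos y$. Write the equation as $\partial_tv=v''+P$, and set $Y=\|v'''\|_{L^2}$. While $\max|v|+Y$ is small, the Wirtinger and Sobolev inequalities give $\|P''\|_{L^2}\leq C(\max|v|+Y)\|v''''\|_{L^2}$, and so
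$$\frac12\frac{d}{dt}Y^2=-\|v''''\|_{L^2}^2-\int v''''\cdot P''\,dy\leq-\frac34Y^2.$$
Thus $Y\leq C\si e^{-3t/4}$. As $|\partial_tv|\leq CY$, we also have $|v|\leq C\si$. The smallness therefore persists, and $v$ exists for all time. Moreover $\|P'\|_{L^2}\leq C\si^2e^{-3t/4}$, so Duhamel's formula gives
$$\|v'+\si e^{-t}\xi\sin y\|_{L^2}\leq C\si^2e^{-3t/4}.$$
Inserting this into \eqref{mean_eq} yields $\frac{d\bar v}{dt}=-\si^2e^{-2t}b_j(\xi)+O(\si^3e^{-3t/2})$, and hence
$$m:=\bar v(S)=-\tfrac{\si^2}2(1-e^{-2S})\,b_j(\xi)+O(\si^3).$$
Now $u^\si(y,t):=v(y,e^{2m_j}t)-m$ solves \eqref{wave_eq}, is smooth in $\si$, and satisfies (a) and (c). Part (b) holds because $|v-m|\leq Ce^{-3S/8}$ at all times later than $S/2$.
\end{proof}

Read backwards in time, the lemma replaces a point $a\in\R^n$ by a loop
\begin{equation}
\label{loop_def}
\ell(y)=a+\si\xi\cos y+\tfrac{\si^2}2b_j(\xi)+w,
\end{equation}
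where $w$ is a small error, and we are free to choose $j$ and the unit vector $\xi$. If $V$ is smooth near $a$ and $|w|\leq\si^2$, then Taylor's theorem gives
\begin{equation}
\label{taylor}
\avg V(\ell(y))\,dy=V(a)+\tfrac{\si^2}2LV(a)+O(|w|+\si^3),
\end{equation}
where $LV:=\frac12\nabla^2V(\xi,\xi)+\nabla V\cdot b_j(\xi)$, and the implied constant is controlled by the first three derivatives of $V$ near $a$.

\begin{rmk}
For the volume density $V=e^{\one\cdot a}$ one finds that $LV=V\sum\xi_i\xi_l$, summed over the pairs $i<l$ with $i,l\neq j$. This sum is empty when $n=2$, which reflects the conservation of area underlying \cite{PT,TY3}. It can have either sign when $n\geq3$.
\end{rmk}

\section{Steering the eigenvalues}

We now show that the loops \eqref{loop_def} can be used to drive $a$ towards the origin. This section is entirely finite dimensional, and is the only place where we need $n\geq3$.

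\begin{defn}
\label{guide_def}
Let $K\subset\R^n$ be open and $V:\R^n\to\R$ be continuous, both invariant under permutations of the coordinates, with $V(0)=0$ and $V>0$ on $K\setminus\{0\}$. We call $(K,V)$ a \emph{guide} if for every $\eta>0$ there exists $c\in(0,1)$ with the following property. For each $a\in K$ with $|a|\geq\eta$, there are an index $j$ and a unit vector $\xi$ such that whenever $0\leq\si\leq c$ and $|w|\leq c\si^2$, the loop \eqref{loop_def} lies in $K$ and
$$\avg V(\ell(y))\,dy\leq(1-c\si^2)V(a).$$
\end{defn}

\subsection{A bounded guide}

For $R\geq1$, define
$$\Psi(a):=|a|+\frac{|a|^2}R-\beta\,\one\cdot a,\qquad K_R:=\{\Psi<0\}.$$
Each $K_R$ is a bounded set shaped like a teardrop, with its tip at the origin. These sets increase with $R$, and their union is $\cone$.

\begin{lem}
\label{drop_lem}
If $R\geq R_0(n)$ and $V(a)=\one\cdot a$, then $(K_R,V)$ is a guide. Moreover, we can require that the loops in Definition \ref{guide_def} satisfy $\Psi(\ell)\leq-c\si^2$.
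\end{lem}

The difficulty is to keep the loops inside $K_R$. Near the boundary we must oscillate tangentially, and the drift has to overcome the curvature of the boundary.

\begin{claim}
\label{drop_claim}
If $R\geq R_0(n)$, then for each $a\in\partial K_R\setminus\{0\}$ we have $\nabla\Psi(a)\neq0$, and there are an index $j$ and a unit vector $\xi\perp\nabla\Psi(a)$ with
$$Q:=\nabla^2\Psi(\xi,\xi)+\nabla\Psi\cdot b_j(\xi)<0\qquad\text{and}\qquad\one\cdot b_j(\xi)\leq-\tfrac12.$$
\end{claim}

\begin{proof}
Write $a=r\om$ with $|\om|=1$, and set $q=r/R$. Then $\beta\,\one\cdot\om=1+q$, and
$$N:=\nabla\Psi(a)=(1+2q)\om-\beta\one,\qquad N\cdot\om=q.$$
The pairs $(q,\om)$ with $q\geq0$, $|\om|=1$ and $\beta\,\one\cdot\om=1+q$ form a compact set that does not depend on $R$. On this set $N\neq0$, since otherwise $q=0$ and $\om=\beta\one$, whereas $|\beta\one|>1$. As $\om$ has positive entries and $N\cdot\om\geq0$, some entry of $N$ is positive. By compactness we can always choose $j$ with $N_j\geq c_0$, for some $c_0=c_0(n)>0$. For a unit vector $\xi\perp N$, \eqref{drift_def} gives
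$$Q=\frac{1-(\xi\cdot\om)^2}r+\frac2R+\big(\xi_j^2-\tfrac12\big)N_j,\qquad\one\cdot b_j(\xi)=-\frac12-\xi_j\sum_{i\neq j}\xi_i.$$

Suppose first that $r\geq\sqrt R$. As $n\geq3$, we can choose $\xi$ orthogonal to both $N$ and $e_j$. Then $\one\cdot b_j(\xi)=-\frac12$, and $Q\leq R^{-1/2}+2R^{-1}-c_0/2<0$ for large $R$.

If instead $r\leq\sqrt R$, then $q\leq R^{-1/2}$. Let $\xi$ be the normalised projection of $\om$ onto $N^\perp$, so that $1-(\xi\cdot\om)^2=q^2/|N|^2\leq q^2/c_0^2$. The entries of $\om$ lie in a fixed compact subset of $(0,\frac23)$, so for large $R$ the entries of $\xi$ lie in $(0,\frac23)$. Hence $\one\cdot b_j(\xi)\leq-\frac12$, and
$$Q\leq\frac{q}{Rc_0^2}+\frac2R-\frac{c_0}{18}<0$$
for large $R$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{drop_lem}]
Fix $\eta>0$. By Claim \ref{drop_claim} and compactness, there are $c_1>0$ and an open neighbourhood $O$ of $\partial K_R\cap\{|a|\geq\eta\}$, bounded and at positive distance from the origin, such that each $a\in O$ admits $j$ and a unit vector $\xi\perp\nabla\Psi(a)$ with $Q\leq-c_1$ and $LV=\one\cdot b_j(\xi)\leq-\frac14$. Since $\nabla^2\Psi\geq0$, Taylor's theorem gives
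$$\Psi(\ell(y))\leq\Psi(a)+\tfrac{\si^2}2Q+C(|w|+\si^3)\leq\Psi(a)-c\si^2$$
if $c$ is small. The remaining points of $K_R\cap\{|a|\geq\eta\}$ form a compact subset of $K_R$. There we take any $j$ and any unit $\xi\perp e_j$, so that $LV=-\frac12$, and $\Psi(\ell)\leq-c$ if $c$ is small. In both cases the inequality for $V$ follows from \eqref{taylor}, because $V$ is bounded on $K_R$.
\end{proof}

\subsection{A global guide}

\begin{lem}
\label{global_lem}
For each $p\in[1,\infty)$ there are a guide $(\R^n,V)$ and a constant $C$ such that $|e^{2a_i}-1|^p\leq CV(a)$ for all $a\in\R^n$ and all $i$.
\end{lem}

\begin{proof}
Set $\theta=1/(2000n)$. Choose a smooth function $\phi$ on $[0,\infty)$ with $\phi(0)=0$, $\phi'>0$ and $\phi''\leq\theta\phi'$, such that $\phi''=-4\phi'$ on $[0,10]$ and $\phi''=\theta\phi'$ on $[11,\infty)$. Fix $r_1\geq11$ so that $\theta/2\leq\phi'/\phi\leq2\theta$ on $[r_1,\infty)$. For a large constant $A$ to be chosen, define
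$$V(a):=\phi(|a|)\,e^{U(a)},\qquad U(a):=4p\log\Big(1+\sum_ie^{(a_i-A)/2}\Big).$$
As $U\geq\max\{0,2p(a_i-A)\}$ for each $i$, the stated lower bound for $V$ holds. On $\{|a|\geq\eta/2\}$, the first three derivatives of $V$ are bounded by $C(\eta)V$. By \eqref{taylor}, it is therefore enough to find $c>0$ such that each $a\neq0$ admits $j$ and $\xi$ with $LV\leq-cV$.

Write $a=r\om$ with $|\om|=1$, and set $\kappa=|\nabla U(a)|$. Then
\begin{align*}
\frac{LV}V&=\frac{L\phi}\phi+LU+\tfrac12(\xi\cdot\nabla U)^2+\frac{\phi'}\phi(\xi\cdot\om)(\xi\cdot\nabla U),\\
L\phi&=\tfrac12\phi''(\xi\cdot\om)^2+\phi'\Big[\frac{1-(\xi\cdot\om)^2}{2r}+\om\cdot b_j(\xi)\Big],
\end{align*}
and the eigenvalues of $\nabla^2U$ are at most $\frac12\max_i\partial_iU$.

We can always arrange that $L\phi\leq-\phi'/20$. For $r\leq10$, take $\xi=\om$ and any $j$. For $r>10$, choose $j$ with $|\om_j|$ least, set $\om^\perp=\om-\om_je_j$, and take $\xi=\frac1{\sqrt2}(e_j+\om^\perp/|\om^\perp|)$. Since $n\geq3$,
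$$\om\cdot b_j(\xi)=-\tfrac12\big(|\om^\perp|+\om_j\big)\leq-\tfrac12\Big(\sqrt{\tfrac23}-\sqrt{\tfrac13}\Big)<-\tfrac19,$$
so $L\phi\leq(\frac\theta2+\frac1{20}-\frac19)\phi'\leq-\phi'/20$. With these choices, wherever $\kappa\leq\frac1{40}$ we have
$$\frac{LV}V\leq-\frac{\phi'}{40\phi}+2\kappa.$$
As $A\to\infty$, $\kappa$ tends to zero uniformly on $\{\max_ia_i\leq r_1\}$. For large $A$, this settles the region $r\leq r_1$. It also settles the region where $r\geq r_1$ and $\kappa\leq\theta/320$.

Finally, suppose that $r\geq r_1$ and $\kappa>\theta/320$. Choose $j$ with $a_j$ greatest. Then $\partial_jU=\max_i\partial_iU\geq\kappa/n$, and $a_j\geq1$ if $A$ is large. Take $\xi$ orthogonal to $e_j$ and $\nabla U$, so that $b_j(\xi)=-\frac12e_j$. Then $LU\leq-\frac14\partial_jU$ and $L\phi\leq\frac\theta2\phi'+\phi'\frac{1-a_j}{2r}\leq\theta^2\phi$, and so
\[\frac{LV}V\leq\theta^2-\frac{\theta}{1280n}<0.\qedhere\]
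\end{proof}

\section{One step back in time}

In this section we transplant the plane waves onto $M$. Fix a guide $(K,V)$ and a bounded measurable metric $g_0$, which is assumed to be continuous unless $K=\R^n$. We call a smooth metric $G$ \emph{admissible for $g_0$} if $\ba(G,g_0)$ takes values in $K$, and then define
$$E(G):=\int_MV(\ba(G,g_0))\,d\mu_{\bar g}.$$

\begin{lem}
\label{step_lem}
There exists $C_0=C_0(n)$, and for each $\eta>0$ there exists $c'=c'(K,V,\eta)>0$, such that the following holds. If $G$ is admissible, $0<\ep\leq c'$ and $\de>0$, then there is a $(C_0\ep,\de)$-step from an admissible metric $G'$ to $G$, with
\begin{equation}
\label{energy_drop}
E(G')\leq E(G)-c'\ep^2\int_{\{|\ba(G,g_0)|\geq\eta\}}V(\ba(G,g_0))\,d\mu_{\bar g}.
\end{equation}
\end{lem}

The essential point is that the gain in \eqref{energy_drop} does not deteriorate as $\de\downto0$, or as $G$ becomes more oscillatory.

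\begin{proof}
We may assume that $\de\leq\ep$. Let $c$ be as in Definition \ref{guide_def}. Take $c'\leq2^{-n-2}c$ so small that Lemma \ref{wave_lem} applies and gives $|w^\si|\leq c\si^2$. We will choose, in this order, a large time $S\geq\log(1/\ep)$, a small number $\vartheta>0$, a finite collection of balls, and a large frequency $\la$.

\emph{The oscillation in one ball.} Let $\Omega$ be the set of Lebesgue points of $g_0$ at which $|\ba(G,g_0)|\geq\eta$. Given $x\in\Omega$, set $a=\ba(G,g_0)(x)$. Let $j$ and $\xi$ be as in Definition \ref{guide_def}, and let $u^\si$ be as in Lemma \ref{wave_lem}. Choose normal coordinates $z$ for $G$, centred at $x$, in which $g_0(x)=\sum_ie^{-2a_i}dz^i\otimes dz^i$. Let $B$ be a closed $G$-geodesic ball centred at $x$ on which $|G_{il}-\de_{il}|\leq\vartheta$. Let $\chi:M\to[0,1]$ be any smooth cutoff function, supported in the interior of $B$, that equals one on the concentric ball of half the radius. On $B$, define
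\begin{equation}
\label{approx_sol}
\check g(t):=G+\sum_i\Big(\exp\big[2u_i^{\ep\chi(z)}(\la z^j,\la^2t)\big]-1\Big)dz^i\otimes dz^i,\qquad G':=\check g(0).
\end{equation}
Since $u^0=0$, this agrees with $G$ near $\partial B$.

If we froze the coefficients of $G$ and $g_0$ at their values at $x$, then $\ba(G',g_0)$ would be a rearrangement of
\begin{equation}
\label{frozen}
a+u^{\ep\chi(z)}(\la z^j,0).
\end{equation}
By Lemma \ref{wave_lem}(c), this point lies on a loop \eqref{loop_def} with $\si=\ep\chi(z)$. These loops, for $\si\in[0,\ep]$, fill a compact subset of $K$. If $g_0$ is continuous, then the error made by freezing tends to zero uniformly as $B$ shrinks, independently of $\la$ and $\chi$. So in all cases $\ba(G',g_0)\in K$ throughout $B$, provided $B$ is small.

Because $x$ is a Lebesgue point and $g_0$ is bounded, freezing changes the averages of $V(\ba(G',g_0))$ and $V(\ba(G,g_0))$ over $B$ by amounts that tend to zero as $B$ shrinks, again independently of $\la$ and $\chi$. As $\la\to\infty$, the average over $B$ of $V$ evaluated at \eqref{frozen} converges to the average over $B$ of
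$$\avg V\big(a+u^{\ep\chi(z)}(y,0)\big)\,dy\leq\big(1-c\ep^2\chi(z)^2\big)V(a).$$
As $V(a)>0$, we deduce that all sufficiently small balls $B$ centred at $x$ satisfy
\begin{equation}
\label{ball_drop}
\limsup_{\la\to\infty}\int_BV(\ba(G',g_0))\,d\mu_{\bar g}\leq\big(1-2^{-n-1}c\ep^2\big)\int_BV(\ba(G,g_0))\,d\mu_{\bar g}.
\end{equation}

\emph{The global metric.} By Vitali's covering theorem, we can select finitely many disjoint balls of this kind that together carry at least two thirds of $\int_\Omega V(\ba(G,g_0))\,d\mu_{\bar g}$. (If $\Omega$ is null we select none.) Define $\check g$ by \eqref{approx_sol} on each ball, and set $\check g=G$ elsewhere. Then $G'=\check g(0)$ is admissible, and \eqref{ball_drop} gives \eqref{energy_drop} for large $\la$. Set $\tau=S\la^{-2}$. By Lemma \ref{wave_lem},
$$D(\check g(t),G)\leq C(n)\ep\ \text{ for all }t,\qquad D(\check g(t),G)\leq C(n)e^{-S/4}\ \text{ for }t\geq\tau.$$
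We fix $S$ so that the last bound is at most $\de/2$.

\emph{The true solution.} In the coordinates of each ball, \eqref{RDT} differs from the equation with Euclidean background by terms containing at most one derivative of the metric. When we substitute \eqref{approx_sol}, these terms are $O(\la)$, as are all terms in which a derivative falls on $G$ or $\chi$. The terms of order $\la^2$ would cancel exactly if $G_{il}$ were equal to $\de_{il}$, by \eqref{wave_eq}. So, by Lemma \ref{wave_lem}(a), $\check g$ satisfies \eqref{RDT} on $M\times[0,\tau]$ up to an error of size at most
$$C(G,\bar g)\,\vartheta\la^2+O(\la),$$
where the second term may depend on all choices other than $\la$.

We apply Lemma \ref{stab_lem} to $\la^2\check g(\la^{-2}t)$, $t\in[0,S]$, with background $\la^2\bar g$. For large $\la$, its hypotheses hold with $A$ depending only on $G$ and $\bar g$, and with $|\mathcal E|\leq2C(G,\bar g)\vartheta$. If $\vartheta$ was chosen small enough in terms of $G$, $\bar g$, $S$ and $\de$, then the solution $\gamma(t)$ starting at $G'$ exists on $[0,\tau]$ and satisfies $D(\gamma(t),\check g(t))\leq\de/2$. For large $\la$ we also have $\tau\leq\de$, so $\gamma$ is the required step.
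\end{proof}

Lemma \ref{step_lem} improves $G$ only on average. The following variant lowers the reference metric everywhere, and will make $\Lambda$ independent of $\alpha$ in Theorem \ref{hprinciple_thm}.

\begin{lem}
\label{slide_lem}
Let $K=K_R$ with $R\geq R_0(n)$. After increasing $C_0(n)$, there exists $c''=c''(n,R)>0$ such that the following holds. If $G$ is admissible for $g_0$, $0<\ep\leq c''$, $0<s\leq c''\ep^2$ and $\de>0$, then there is a $(C_0\ep,\de)$-step to $G$ from a metric $G''$ that is admissible for $e^{-2s}g_0$.
\end{lem}

\begin{proof}
For $s'\geq0$ we have
$$\Psi(a+s'\one)-\Psi(a)\leq s'\sqrt n\,\Big(1-\beta\sqrt n+\frac{2|a|+s'\sqrt n}R\Big).$$
Fix $\eta=\eta(n)>0$ so that the right-hand side is nonpositive whenever $|a|\leq2\eta$ and $s'\leq\eta$.

Repeat the construction of Lemma \ref{step_lem} with this $\eta$, and with $\de$ replaced by a small number $\de'\leq\min\{\ep,\de/2\}$. The set $\Omega$ is now compact. We can select the balls, and cutoff functions that equal one on slightly smaller open balls, so that these smaller balls cover all of $\Omega$ except a compact set $Z$ of measure less than $\de'$. If the balls are small enough, then Lemma \ref{drop_lem} gives $\Psi(\ba(G',g_0))\leq-c\ep^2/2$ on the smaller balls. Outside $\Omega$ we have $|\ba(G',g_0)|\leq\eta+C\ep\leq2\eta$. So if $c''$ is small, then
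$$\ba(G',g_0)+s'\one\in K_R\quad\text{ on }M\setminus Z,\text{ for all }s'\in[0,s].$$

Before choosing $\la$, pick a smooth $\psi:M\to[0,1]$ that equals one on $Z$ and whose support has measure less than $\de'$. Set $f=e^{-2s\psi}$ and $G''=fG'$. Then
$$\ba(G'',e^{-2s}g_0)=\ba(G',g_0)+s(1-\psi)\one\in K_R$$
throughout $M$.

Now use $f\,\check g(t/f)$ in place of $\check g(t)$ as the approximate solution. If $f$ were constant then this would be a parabolic rescaling, and the terms in which a derivative falls on $f$ are $O(\la)$ for $t\leq S\la^{-2}$. The last part of the previous proof therefore applies. It gives a $(C\ep,\de')$-step from $G''$ to $fG$. The final metric of this step is within $C\ep$ of $G$ with respect to $D$, and within $C(G,\bar g)\sqrt{\de'}$ of $G$ in $L^2$. If $\de'$ is small, then by Lemma \ref{L2_lem} the solution continues as a $(C\ep,\de/2)$-step to $G$.
\end{proof}

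\section{Infinitely many steps}

\subsection{Joining the steps}

Let $\hat g(t)$, $t\in[0,T]$, be a solution and set $G_0=\hat g(0)$. We consider inductive constructions of the following form. At stage $k\geq1$ we select a number $\ep_k\in(0,1]$, then a tolerance $\de_k>0$, and then an $(\ep_k,\de_k)$-step $\gamma_k$, of duration $\tau_k$, from a new metric $G_k$ to $G_{k-1}$. The sequence $\ep_k$ is required to be nonincreasing and to tend to zero.

\begin{lem}
\label{join_lem}
If each $\de_k$ is chosen sufficiently small, depending on the preceding choices, then there exist a tame solution $g(t)$, $t\in(0,T]$, and times $t_k\downto0$, such that
\begin{equation}
\label{shadow}
D(g(t),G_{k-1})\leq3\ep_k\quad\text{ for }t\in[t_{k+1},t_{k-1}].
\end{equation}
Moreover, $g$ can be made arbitrarily close to $\hat g$ in $C^\infty_{loc}(M\times(0,T])$.
\end{lem}

\begin{proof}
Fix $0<\kappa<\min\{1,T\}$. We require that $\de_1\leq\kappa/2$ and $\de_{k+1}\leq\tau_k/4$. Set $s_k=\tau_1+\dots+\tau_k$ and $t_k=\sum_{l>k}\tau_l$, so that
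$$t_k\leq\tfrac13t_{k-1},\qquad t_{k-1}\leq2\de_k.$$

Let $g^{(k)}$ be the solution that starts at $G_k$ at time $-s_k$, so $g^{(0)}=\hat g$. On $[-s_k,-s_{k-1}]$ it is a time translate of $\gamma_k$, and at time $-s_{k-1}$ it is within $\de_k$ of $g^{(k-1)}$. Apply Lemma \ref{stab_lem} with $\check g=g^{(k-1)}$ and $\mathcal E=0$. By induction, if $\de_k$ is small then $g^{(k)}$ exists until time $T$, and
$$D\big(g^{(k)}(t),g^{(k-1)}(t)\big)\leq2^{-k}\kappa\,\ep_k\quad\text{ for }t\in[-s_{k-1},T].$$
As $s_k\uparrow t_0$, the limit $g(t):=\lim_{k\to\infty}g^{(k)}(t-t_0)$ exists locally uniformly for $t\in(0,T+t_0]$. By Lemma \ref{reg_lem} the convergence is smooth, so $g$ is a solution. We have $t_0\leq\kappa$ and $D(g(t+t_0),\hat g(t))\leq\kappa$ for $t\in[0,T]$. Hence $g\to\hat g$ in $C^\infty_{loc}(M\times(0,T])$ as $\kappa\downto0$, again by Lemma \ref{reg_lem}.

For $t\in[t_k,t_{k-1}]$, the metric $g(t)$ is within $\ep_k$ of $\gamma_k(t-t_k)$, and so within $2\ep_k$ of $G_{k-1}$. Using this for both $k$ and $k+1$, together with $D(G_k,G_{k-1})\leq\ep_k$, gives \eqref{shadow}.

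It remains to check that $g$ is tame. Let $t\in[t_k,t_{k-1}]$ with $k$ large. Then $[t/2,t]\subset[t_{k+1},t_{k-1}]$, and $t\leq2\de_k$ is as small as we wish in terms of $k$, $\ep_k$ and $G_{k-1}$. We may therefore assume that $t^{1/10}\bar g\leq g(t)\leq t^{-1/10}\bar g$, and that Lemma \ref{reg_lem} applies with $G=G_{k-1}$ and $r^2=t/2$ for all $m\leq k$. This gives
$$t^{m/2}|\nabla^mg(t)|_{g(t)}\leq C(n,m)\sqrt{\ep_k},\qquad 1\leq m\leq k,$$
where $\nabla$ is the connection of $G_{k-1}$. The difference $\bar\nabla^mg-\nabla^mg$ is linear in $g,\nabla g,\dots,\nabla^{m-1}g$, with coefficients depending only on $G_{k-1}$ and $\bar g$. Replacing $\nabla$ by $\bar\nabla$ thus changes the left-hand side by at most $C(G_{k-1},\bar g,k)\sqrt t$, which we may assume is less than $\ep_k$.
\end{proof}

\subsection{Proofs of the main theorems}

From now on the tolerances $\de_k$ are always chosen as in Lemma \ref{join_lem}.

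\begin{claim}
\label{descent_claim}
Starting from any admissible metric, Lemma \ref{step_lem} can be iterated so that $\ep_k$ is nonincreasing, $\ep_k\to0$ and $E(G_k)\downto0$.
\end{claim}

\begin{proof}
Set $v(\eta)=\mu_{\bar g}(M)\max_{|a|\leq\eta}|V(a)|$. Fix $\eta>0$ and a sufficiently small $\ep\leq c'$. By \eqref{energy_drop}, no step increases $E$, and
$$E(G_k)\leq E(G_{k-1})-c'\ep^2\big(E(G_{k-1})-v(\eta)\big),$$
whatever the value of $\de_k$. So after finitely many steps, $E\leq v(\eta)+\eta$. We then halve $\eta$, reduce $\ep$ by a factor of at least two so that it is below the new $c'$, and repeat. The claim follows because $v(\eta)\to0$ as $\eta\downto0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{meas_thm}]
Use the guide of Lemma \ref{global_lem}, for which every smooth metric is admissible. By Claim \ref{descent_claim}, $\|G_k-g_0\|_{L^p}^p\leq CE(G_k)\to0$. By \eqref{shadow}, the solution from Lemma \ref{join_lem} satisfies
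$$\|g(t)-g_0\|_{L^p}\leq\|G_{k-1}-g_0\|_{L^p}+C\ep_k\|G_{k-1}\|_{L^p}\quad\text{ for }t\in[t_k,t_{k-1}],$$
and this tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hprinciple_thm}]
The image of $\ba(g_1,g_0)$ is a compact subset of $\cone$, so it lies in $K_R$ for some $R\geq R_0(n)$. If $g_1=\alpha_1g_0$ with $\alpha_1\in(1,2]$, then $R$ can be chosen to depend only on $n$. Use the guide of Lemma \ref{drop_lem}, and set $\Lambda=2\sup_{a\in K_R}e^{2|a|}$.

The metric $G_0=\alpha g_1$ is admissible for $\alpha g_0$. Finitely many applications of Lemma \ref{slide_lem} lead to a metric that is admissible for $g_0$. We then continue as in Claim \ref{descent_claim}, and apply Lemma \ref{join_lem}. Points of $K_R$ have positive entries, so $g_0\leq G_k\leq\frac\Lambda2g_0$ for large $k$, and (i) follows from \eqref{shadow}. Since $V(a)\geq|a|$ on $K_R$, we have $G_k\to g_0$ in $L^1$. Together with \eqref{shadow} and (i), this gives (ii).

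By (i), the functions $d_{g(t)}$ are uniformly Lipschitz and $\liminf_{t\downto0}d_{g(t)}\geq d_{g_0}$. Fix $x\in M$, and let $f$ be a uniform limit of $f_t=d_{g(t)}(x,\cdot)$ along a sequence of times tending to zero. Almost everywhere, $|df_t|_{g_0}^2$ is at most the largest eigenvalue of $g(t)$ with respect to $g_0$, which tends to one in $L^1$. By weak lower semicontinuity, $|df|_{g_0}\leq1$ almost everywhere. As $g_0$ is continuous and $f(x)=0$, this implies that $f\leq d_{g_0}(x,\cdot)$. Hence $d_{g(t)}\to d_{g_0}$ pointwise, and so uniformly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonuniq_thm}]
Let $g^*(t)$ be the solution starting smoothly at $g_0$. For $\alpha_1\in[1,2]$, the solution starting at $\alpha_1g_0$ is $\alpha_1g^*(t/\alpha_1)$. If $T$ is small, then its volume at time $T$ is a nonconstant continuous function of $\alpha_1$. Apply Theorem \ref{hprinciple_thm} to each of these solutions with $\alpha_1>1$. The resulting tame solutions have volumes at time $T$ that are dense in an interval, so infinitely many of the associated Ricci flows are pairwise nonisometric. Since $\Phi_t$ is an isometry from $\ti g(t)$ to $g(t)$, the three stated properties follow from Theorem \ref{hprinciple_thm} and Lemma \ref{tame_lem}.
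\end{proof}

\begin{proof}[Proof of Theorem \ref{nolimit_thm}]
Let $\hat g$ be the solution starting at $2\bar g$, on a short interval $[0,T]$.

For (i), choose $R\geq R_0(n)$ so that $2\bar g$ is admissible for $\bar g$. Apply Lemma \ref{slide_lem} at every stage, taking $\ep=c''k^{-1/2}$ and $s=c''\ep^2$ at stage $k$; we may assume that $C_0c''\leq1$. The sum of the numbers $s$ diverges and $K_R$ is bounded, so $G_k\to0$ uniformly. By \eqref{shadow}, $g(t)\to0$ uniformly, and we let $\ti g_1$ be the associated Ricci flow.

For (ii), pick smooth metrics $h_m$ such that $h_m=\frac1m\bar g$ for even $m$, and such that every Radon measure on $M$ is a weak subsequential limit of $\mu_{h_m}$. Use the guide of Lemma \ref{global_lem} with $p=n$. As every smooth metric is admissible, we may change $g_0$ whenever we like. For $m=1,2,\dots$ in turn, follow Claim \ref{descent_claim} with $g_0=h_m$ until we reach a new stage $k_m$ at which $\ep_{k_m}\leq1/m$ and
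$$\|G_{k_m}-h_m\|_{L^n}+|\mu_{G_{k_m}}-\mu_{h_m}|(M)\leq\tfrac1m.$$
This is possible because the volume density depends continuously in $L^1$ on the metric in $L^n$. Let $g(t)$ be given by Lemma \ref{join_lem}, and let $\ti g_2$ be the associated Ricci flow. By \eqref{shadow}, $D(g(t_{k_m}),G_{k_m})\to0$. So every Radon measure is a weak subsequential limit of $\mu_{g(t_{k_m})}$, and by Lemma \ref{tame_lem} the same is true of $\mu_{\ti g_2(t_{k_m})}$.

Both flows have curvature $o(1/t)$ by Lemma \ref{tame_lem}, so it remains to control the diameter of $\ti g_2$. For any smooth metric $g$, the embedding $W^{1,2n}\subset C^0$, applied to $d_g(x,\cdot)$, gives $\diam(M,g)\leq C\|g\|_{L^n}^{1/2}$. Hence the diameter of $\ti g_2(t_{k_m})$ tends to zero along even $m$. For small $t$ we have $|\Rm|\leq1/t$, so the distance distortion estimate \cite[Lemma 8.3(b)]{Perelman} gives
$$d_{\ti g_2(s)}\leq d_{\ti g_2(t)}+C(n)\sqrt t\quad\text{ for all }s\in(0,t].$$
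Taking $t=t_{k_m}$ with $m$ even and large shows that $\diam(M,\ti g_2(s))\to0$ as $s\downto0$.
\end{proof}

\end{document}
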